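\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, hmargin=1.3in, vmargin=1.35in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\previewname}{}
\newtheorem*{innerpreview}{\previewname}
\newenvironment{preview}[1]
  {\renewcommand{\previewname}{#1}\begin{innerpreview}}{\end{innerpreview}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\norm}[1]{\lVert#1\rVert}
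\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\title{Which Borel Actions Are Separated by Entire Functions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a Borel action of \(\C^{d}\), free or not, embeds into the translation action on
  entire functions if and only if it carries a non-degenerate Borel plurisubharmonic function.  This
  replaces the polynomially convex toast in a theorem of Duckworth and Slutsky by a necessary and
  sufficient condition.  A free action satisfies the condition off a null set for any Borel
  probability measure.  For every \(d \ge 2\), however, there is a free action that violates it, and
  so polynomially convex toasts need not exist.  The obstruction is a finite union of disjoint closed
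  unit balls that is not polynomially convex.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let \(\C^{d} \acts X\) be a Borel action on a standard Borel space.  For a function \(F\) on \(X\)
and a point \(x \in X\), write \(F_{x}(z) = F(z \cdot x)\).  A Borel function \(F : X \to \C\) is
\emph{Borel entire} if each \(F_{x}\) belongs to the Fr\'echet space \(\cE_{d}\) of entire functions
on \(\C^{d}\).  It is \emph{separating} if, in addition, \(F_{x} \ne F_{y}\) whenever \(x \ne y\).  A
separating Borel entire function is thus the same thing as an equivariant Borel embedding of \(X\)
into \(\cE_{d}\), on which \(\C^{d}\) acts by translations.

Weiss~\cite{weiss} for \(d = 1\), and Gl\"ucksam and Weiss~\cite{gw} for all \(d\), showed that a free
probability measure-preserving action has a non-constant entire function on an invariant conull set.
When \(d = 1\), no measure is needed~\cite{ssw}.  Duckworth and Slutsky~\cite[Thm.~4.3]{ds} produced a
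separating function for each free Borel action that has a \emph{polynomially convex Borel toast}.
This is a Borel exhaustion of the orbits by nested compact regions, in which the immediate subregions
of any region have a polynomially convex union~\cite[Defs.~3.1 and~3.2]{ds}.  They asked whether every
free Borel action has such a toast, and whether the null set can be avoided~\cite[Question~4.5]{ds}.

Our main result characterizes the actions that have a separating function.  Call a Borel function
\(u : X \to \R\) \emph{Borel plurisubharmonic} if each \(u_{x}\) is plurisubharmonic.  For a function
\(f\) on \(\C^{d}\), consider the complex subspace
\[N(f) = \{v \in \C^{d} : f(z + tv) = f(z) \text{ for all } z \in \C^{d},\ t \in \C\}.\]
Stabilizers of Borel actions are closed~\cite[9.17]{kechris}, and we say that \(u\) is
\emph{non-degenerate} if \(N(u_{x})\) is the identity component of \(\Stab(x)\) for every \(x\).  For
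a free action, this only asks that no \(u_{x}\) be invariant under a complex line of translations.

\begin{preview}{Theorem~\ref{thm:main}}
  A Borel action of \(\C^{d}\) admits a separating Borel entire function if and only if it admits a
  non-degenerate Borel plurisubharmonic function.
\end{preview}

A polynomially convex toast yields a non-degenerate function, so this contains the theorem of
Duckworth and Slutsky (Remark~\ref{rem:examples}).  The criterion also removes the invariance of the
measure from~\cite[Cor.~4.4]{ds}.

\begin{preview}{Corollary~\ref{cor:measure}}
  For any free Borel action \(\C^{d} \acts X\) and any Borel probability measure \(\mu\) on \(X\),
  some invariant \(\mu\)-conull Borel set admits a separating Borel entire function.
\end{preview}

One would like to dispense with the null set altogether.  In several variables this is impossible,
even if ``separating'' is weakened to ``non-constant'' and a meager set may be discarded.  Both
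questions of~\cite{ds} therefore have a negative answer.

\begin{preview}{Theorem~\ref{thm:liouville}}
  Let \(d \ge 2\), and let \(Y\) be an invariant comeager Borel set for the translation action on
  \(C(\C^{d},\R)\), for instance the free part.  Every Borel plurisubharmonic or Borel entire function
  on \(Y\) is constant on the orbit of a generic point.  In particular, the free part admits neither a
  separating Borel entire function nor a polynomially convex Borel toast.
\end{preview}

Baire category has been used before to exclude toasts of special form, such as layered or rectangular
ones~\cite{gjks, bblw}.  The obstruction here is complex-analytic.  Throughout, \(B_{r}\) is the
closed ball of radius \(r\) about the origin.

\begin{preview}{Theorem~\ref{thm:balls}}
  Let \(d \ge 2\) and \(s \ge 1\).  For all sufficiently large \(R\) there is a finite set
  \(A \subseteq \partial B_{R}\), with distinct points at least \(s\) apart, such that
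  \(\max_{B_{R}} u \le \max_{A + B_{1}} u\) for every plurisubharmonic function \(u\) on \(\C^{d}\).
\end{preview}

For \(s = 3\), we get finitely many pairwise disjoint closed unit balls whose union has all of
\(B_{R}\) in its polynomial hull.  Kallin~\cite{kallin} proved that the union of three disjoint closed
balls is polynomially convex.  Whether this holds for any finite number of balls is an old problem
(see~\cite{nemirovski, gorai}).  The answer is positive when the centers lie in \(\R^{d}\), by a theorem
of Khudaiberganov, and Nemirovski~\cite{nemirovski} showed that such unions are always rationally
convex.  Theorem~\ref{thm:balls} shows that the general answer is negative.  It uses very many balls
and does not decide the case of four.

The positive results do not use approximation over a toast.  As in~\cite{ds}, points of \(X\) are
recognized from data placed on a cross-section, but we install these data in a single step, by a
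Poincar\'e series in a weighted Bergman space.  Section~\ref{sec:interpolation} constructs this
series.  Section~\ref{sec:obstruction}, which is independent of it, proves
Theorems~\ref{thm:balls} and~\ref{thm:liouville}.  Section~\ref{sec:separating} contains the proofs of
Theorem~\ref{thm:main} and its corollary.

\section{Interpolating Cross-Sections}
\label{sec:interpolation}

For \(\cC \subseteq X\), put \(\cC_{x} = \{z \in \C^{d} : z \cdot x \in \cC\}\).  By a
\emph{cross-section} we mean a Borel set \(\cC\) such that each \(\cC_{x}\) is non-empty and consists
of isolated points.  By the Luzin--Novikov theorem~\cite[18.10]{kechris}, the countable sets
\(\cC_{x}\) can be enumerated by Borel functions of \(x\), so quantifiers and sums over \(\cC_{x}\)
preserve Borelness.  Kechris~\cite{kechris1992} showed that any Borel action of \(\C^{d}\) has a Borel
set \(\cC\) meeting every orbit and a neighborhood \(U\) of \(0\) such that
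\((U \cdot c) \cap \cC = \{c\}\) for all \(c \in \cC\).  Hence cross-sections exist whenever all
stabilizers are discrete.

In this section we prescribe the values and gradients of a Borel entire function on a suitable
cross-section.  The tools are classical.  We use H\"ormander's estimate with singular weights, as
in~\cite{bombieri}, and we pass from square-summable to summable families by taking products, as in
the theory of interpolating sequences~\cite[Ch.~VII]{garnett}.  For Poincar\'e series along the leaves
of a lamination, see~\cite{ghys}.

Write \(\partial_{j} = \partial/\partial z_{j}\) for \(1 \le j \le d\), and let \(\partial_{0}\) be
the identity operator.  The Levi form of \(\phi\) is
\(\Lev \phi(z;v) = \sum_{j,k \ge 1} \partial_{j}\bar\partial_{k}\phi(z) v_{j}\bar v_{k}\).

\begin{theorem}[{cf.~\cite[Lem.~4.4.1]{hormander}}]
  \label{thm:hormander}
  Let \(\psi\) be plurisubharmonic on \(\C^{d}\) and smooth on a non-empty open set \(U\), with
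  \(\Lev \psi(z;v) \ge |v|^{2}\) for \(z \in U\).  If \(\beta\) is a smooth \(\bar\partial\)-closed
  \((0,1)\)-form with compact support in \(U\), then \(\beta = \bar\partial w\) for a smooth function
  \(w\) with \(\int |w|^{2}e^{-\psi} \le 2\int |\beta|^{2}e^{-\psi}\).
\end{theorem}

The cited lemma concerns \(C^{2}\) strictly plurisubharmonic weights.  The version above follows in
the usual way: apply it to \(\psi_{\epsilon} + \epsilon|z|^{2}\), where
\(\psi_{\epsilon} \downarrow \psi\) are the standard regularizations, and take a weak limit.

Fix a smooth function \(0 \le \chi \le 1\) that is compactly supported in the interior of \(B_{1}\)
and equals \(1\) on \(B_{1/2}\).  The function \(\sigma(z) = (d+1)\chi(z)\log|z|^{2}\) is non-positive,
smooth away from \(0\), and plurisubharmonic near \(0\).  Fix \(\kappa \ge 1\) such that
\(\Lev\sigma(z;v) \ge (1 - \kappa)|v|^{2}\) for all \(z \ne 0\).

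\begin{definition}
  Let \(\phi \ge 0\) be smooth and plurisubharmonic on \(\C^{d}\), let \(\Lambda \subseteq \C^{d}\),
  and let \(0 < r \le 1\).  The pair \((\phi, \Lambda)\) is \emph{\((r,M)\)-regular} if the balls
  \(a + B_{r}\), \(a \in \Lambda\), are pairwise disjoint, and on each of them \(\phi \le M\) and
  \(\Lev\phi(z;v) \ge \kappa r^{-2}|v|^{2}\).
\end{definition}

Let \(\cH_{\phi}\) be the Hilbert space of entire functions with
\(\norm{f}_{\phi}^{2} = \int|f|^{2}e^{-\phi} < \infty\).

\begin{lemma}
  \label{lem:dual}
  Let \((\phi,\Lambda)\) be \((r,M)\)-regular, and put \(J = \Lambda \times \{0, \ldots, d\}\).  For
  each \((a,j) \in J\) there is a unique function \(g_{a,j}\) of least norm among the
  \(g \in \cH_{\phi}\) that satisfy
  \begin{equation}
    \label{eq:jets}
    \partial_{k}g(b) = \delta_{ab}\delta_{jk} \quad \text{for all } (b,k) \in J.
  \end{equation}
  Moreover, \(\sum_{(a,j) \in J}|g_{a,j}|^{2}\) is locally bounded on \(\C^{d}\).
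\end{lemma}

\begin{proof}
  The operator \(T : \cH_{\phi} \to \ell^{2}(J)\), \(Tf = (\partial_{j}f(a))_{(a,j) \in J}\), is
  bounded, by Cauchy's estimates on the disjoint balls \(a + B_{r}\), where \(e^{-\phi} \ge e^{-M}\).
  We show that it is onto.  The function
  \[\psi(z) = \phi(z) + \sum_{a \in \Lambda}\sigma\bigl((z-a)/r\bigr)\]
  is plurisubharmonic, satisfies \(\psi \le \phi\), and has Levi form at least \(|v|^{2}\) on the union
  \(U\) of the punctured balls \(0 < |z-a| < r\).  Given a finitely supported \(\xi \in \ell^{2}(J)\), let
  \[h(z) = \sum_{a \in \Lambda}\chi\bigl((z-a)/r\bigr)
    \Bigl(\xi_{a,0} + \sum_{j=1}^{d}\xi_{a,j}(z_{j} - a_{j})\Bigr).\]
  The form \(\bar\partial h\) has compact support in \(U\), and \(e^{-\psi} \le 4^{d+1}\) on this
  support.  Theorem~\ref{thm:hormander} gives \(w\) with \(\bar\partial w = \bar\partial h\) and
  \(\int|w|^{2}e^{-\psi} \le C\norm{\xi}^{2}\), where \(C\) does not depend on \(\xi\).  Near any
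  \(a \in \Lambda\), the function \(w\) is holomorphic and \(|w|^{2}|z-a|^{-2d-2}\) is integrable, so
  \(w\) and its gradient vanish at \(a\).  Thus \(f = h - w\) is entire, \(Tf = \xi\), and
  \(\norm{f}_{\phi} \le C'\norm{\xi}\).  Every vector in \(\ell^{2}(J)\) is an absolutely convergent
  sum of finitely supported ones, so \(T\) is onto.

  The restriction of \(T\) to \((\ker T)^{\perp}\) therefore has a bounded inverse \(S\), and the
  functions \(g_{a,j}\) are the images under \(S\) of the standard basis.  The quantity
  \((\sum|g_{a,j}(z)|^{2})^{1/2}\) is the norm of the functional \(\xi \mapsto (S\xi)(z)\).  It is
  locally bounded in \(z\), because so is the norm of evaluation at \(z\) on \(\cH_{\phi}\).
\end{proof}

To obtain regular pairs, we average along orbits.  Fix a smooth function \(\eta \ge 0\) that is
positive exactly on the interior of \(B_{1}\).  For a Borel plurisubharmonic \(u\), set
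\[\phi^{n}(x) = \int_{\C^{d}}\eta(z/n)\,e^{u(z \cdot x)}\,d\!\vol(z), \qquad n \ge 1.\]
These functions are non-negative, Borel plurisubharmonic, and smooth along orbits.

\begin{lemma}
  \label{lem:smoothing}
  A complex subspace \(W \subseteq \C^{d}\) satisfies \(W \cap N(u_{x}) = \{0\}\) if and only if
  \(\Lev\phi^{n}_{x}(0;\cdot)\) is positive definite on \(W\) for some \(n\).
\end{lemma}

\begin{proof}
  For \(v \in \C^{d}\), the distribution \(m_{v} = \Lev e^{u_{x}}(\cdot\,;v)\) is a positive measure,
  and \(\Lev\phi^{n}_{x}(0;v) = \int\eta(z/n)\,dm_{v}(z)\).  If \(v \in N(u_{x})\), then \(m_{v} = 0\).
  Conversely, if \(m_{v} = 0\), then the standard regularizations of \(e^{u_{x}}\) are non-negative
  and harmonic, hence constant, on each complex line parallel to \(v\).  They converge pointwise to
  \(e^{u_{x}}\), so \(v \in N(u_{x})\).  The open sets \(\{v : \Lev\phi^{n}_{x}(0;v) > 0\}\) therefore
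  increase to \(\C^{d} \setminus N(u_{x})\).  Now use compactness of the unit sphere of \(W\).
\end{proof}

\begin{lemma}
  \label{lem:interpolation}
  Let \(u\) be a Borel plurisubharmonic function with \(N(u_{x}) = \{0\}\) for all \(x\), and let
  \(\cC\) be a cross-section.  There is a cross-section \(\cD \subseteq \cC\) with the following
  properties.
  \begin{enumerate}
  \item\label{item:canonical} If \(u_{x} = u_{y}\) and \(\cC_{x} = \cC_{y}\), then
    \(\cD_{x} = \cD_{y}\).
  \item\label{item:jets} For all bounded Borel \(\alpha_{0}, \ldots, \alpha_{d} : \cD \to \C\), there
    is a Borel entire function \(F\) such that \(\partial_{j}F_{c}(0) = \alpha_{j}(c)\) for
    \(c \in \cD\) and \(0 \le j \le d\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  A \emph{type} is a tuple \((n,k,r,M)\), where \(n,k,M\) are positive integers and \(r \in (0,1]\) is
  rational.  Say that \(c \in \cC\) has this type if \(\cC_{c} \cap B_{2r} = \{0\}\) and the pair
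  \((k\phi^{n}_{c}, \{0\})\) is \((r,M)\)-regular.  This is a Borel condition.  Every \(c \in \cC\) has
  some type: take \(n\) from Lemma~\ref{lem:smoothing}, then a small \(r\), then a large \(k\), and
  finally a large \(M\).

  Enumerate the types, and let \(t(x)\) be the first type possessed by a point of \(\cC\) in the orbit
  of \(x\).  The function \(t\) is Borel and invariant.  The cross-section
  \(\cD = \{c \in \cC : c \text{ has type } t(c)\}\) satisfies~\eqref{item:canonical}, since the
  types of \(a \cdot x\), \(a \in \cC_{x}\), are determined by \(a\), \(u_{x}\), and \(\cC_{x}\).
  Define \(\phi(x) = k\phi^{n}(x)\) when \(t(x) = (n,k,r,M)\).  The pair \((\phi_{x}, \cD_{x})\) is
  then \((r,M)\)-regular.

  For \(c \in \cD\), let \(g^{c}_{j}\) be the function that Lemma~\ref{lem:dual} assigns to the pair
  \((\phi_{c},\cD_{c})\) and the index \((0,j)\).  We check that \(c \mapsto g^{c}_{j} \in \cE_{d}\)
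  is Borel.  The set \(P\) of all \((c,g) \in \cD \times \cE_{d}\) satisfying the corresponding
  conditions~\eqref{eq:jets} is Borel, and so is the function
  \((c,g) \mapsto \norm{g}_{\phi_{c}} \in [0,\infty]\).  For each real \(s\), the set
  \(\{(c,g) \in P : \norm{g}_{\phi_{c}} \le s\}\) has compact sections, by Montel's theorem and
  Fatou's lemma, so its projection to \(\cD\) is Borel~\cite[18.18]{kechris}.  Hence the least norm is
  a Borel function of \(c\).  It follows that \(c \mapsto g^{c}_{j}\) has a Borel graph, and so is Borel.

  Now put
  \[F(x) = \sum_{a \in \cD_{x}}\sum_{j=0}^{d}
    \alpha_{j}(a \cdot x)\,g^{a \cdot x}_{0}(-a)\,g^{a \cdot x}_{j}(-a).\]
  Fix \(x\), and let \(g_{a,j}\) be the functions of Lemma~\ref{lem:dual} for \((\phi_{x},\cD_{x})\).
  By uniqueness, \(g_{a,j}(z) = g^{a \cdot x}_{j}(z-a)\).  Since \(\cD_{z \cdot x} = \cD_{x} - z\), we get
  \[F_{x} = \sum_{a \in \cD_{x}}\sum_{j=0}^{d}\alpha_{j}(a \cdot x)\,g_{a,0}\,g_{a,j}.\]
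  By Lemma~\ref{lem:dual} and the Cauchy--Schwarz inequality, the sum of the absolute values of the
  terms is locally bounded.  So \(F\) is well defined and Borel, and by Vitali's theorem the series
  for \(F_{x}\) converges locally uniformly.  The product \(g_{a,0}g_{a,j}\) again
  satisfies~\eqref{eq:jets}, and termwise differentiation gives~\eqref{item:jets}.
\end{proof}

\section{An Obstruction to Polynomially Convex Toasts}
\label{sec:obstruction}

In this section \(d \ge 2\), and \(\ip{z}{w} = \sum z_{j}\bar w_{j}\).  We first scatter widely
separated points over a large sphere so that every complex tangent hyperplane passes close to one of
them, at a bounded distance from the point of tangency.

\begin{lemma}
  \label{lem:scatter}
  For every \(s \ge 1\) there is \(L \ge 1\) such that, for all sufficiently large \(R\), some finite
  set \(A \subseteq \partial B_{R}\) has the following properties.
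  \begin{enumerate}
  \item\label{item:separated} Distinct points of \(A\) are at least \(s\) apart.
  \item\label{item:tangent} For each \(q \in \partial B_{R}\) there are \(a \in A\) and
    \(v \in B_{L}\) with \(\ip{v}{q} = 0\) and \(|q + v - a| \le 1/2\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  We may assume that \(s\) is an integer.  Put \(m = 7s\), \(\ell = 5ms\), and \(L = 2\ell\), and let
  \(R \ge 8\ell^{2}\).  Equip \(\partial B_{R}\) with the pseudometric
  \(\delta(p,q) = \min_{\theta \in \R}|p - e^{i\theta}q|\), and choose a maximal set \(P\) whose
  points are at \(\delta\)-distance greater than \(\ell\) from each other.  It is finite.  For each
  \(b \in P\), pick a unit vector \(\tau\) with \(\ip{\tau}{b} = 0\), which is possible because
  \(d \ge 2\), and set
  \[b_{j} = \sqrt{1 - (js/R)^{2}}\;b + js\,\tau, \qquad 0 \le j < m.\]
  Then \(|b_{j}| = R\), \(\ip{b_{j}}{b}\) is real, and \(|b_{j} - b| \le 2ms \le \ell/2\).  Choose a
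  multiple \(n\) of \(m\) in \([4\pi R, 8\pi R]\), and let
  \[A = \{e^{2\pi i k/n}b_{j} : b \in P,\ 0 \le j < m,\ k \equiv j \ (\mathrm{mod}\ m)\}.\]

  Points that come from different \(b\) are at least \(\ell - 4ms \ge s\) apart.  Points with the same
  \(b\) and different \(j\) are at least \(s\) apart, because the \(1\)-Lipschitz function
  \(|\ip{\cdot}{\tau}|\) equals \(js\) at \(e^{i\theta}b_{j}\).  Points with the same \(b\) and \(j\)
  are the vertices of a regular polygon with side
  \(2R\sin(\pi m/n) \ge 4Rm/n \ge m/(2\pi) > s\).  This proves~\eqref{item:separated}.

  Given \(q \in \partial B_{R}\), choose \(b \in P\) with \(\delta(q,b) \le \ell\), and \(\theta\) such
  that \(b' = e^{i\theta}b\) is closest to \(q\).  Then \(|b' - q| \le \ell\) and \(\ip{b'}{q}\) is
  real.  Choose an integer \(k\) with \(R\,|\theta - 2\pi k/n| \le 1/4\), let \(j\) be its residue
  modulo \(m\), and put \(a = e^{2\pi ik/n}b_{j} \in A\) and \(a' = e^{i\theta}b_{j}\).  We have
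  \(|a - a'| \le 1/4\) and \(|a - q| \le L\).  If \(p, p' \in \partial B_{R}\) and \(\ip{p}{p'}\) is
  real, then \(\ip{p-p'}{p'} = -|p-p'|^{2}/2\).  Hence
  \[|\ip{a'-q}{q}| \le |\ip{a'-b'}{b'}| + |\ip{a'-b'}{q-b'}| + |\ip{b'-q}{q}|
    \le 2\ell^{2} \le R/4.\]
  So the projection of \(a - q\) to \(\C q\) has length at most \(1/2\), and we take \(v\) to be its
  projection to the orthogonal complement.
\end{proof}

The next proof uses an analytic disc of Hartogs type.  It is a quantitative relative of the
propagation of holomorphic extendability along complex curves in a hypersurface~\cite{ht}.

\begin{theorem}
  \label{thm:balls}
  Let \(d \ge 2\) and \(s \ge 1\).  For all sufficiently large \(R\) there is a finite set
  \(A \subseteq \partial B_{R}\), with distinct points at least \(s\) apart, such that
  \(\max_{B_{R}} u \le \max_{A + B_{1}} u\) for every plurisubharmonic function \(u\) on \(\C^{d}\).
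\end{theorem}

\begin{proof}
  Take \(L\) from Lemma~\ref{lem:scatter} and put \(\lambda = 16\log(4L) > 20\).  Let
  \(R \ge 41\lambda L^{2}\) be large enough for the lemma, and let \(A\) be the resulting set.  Suppose
  that \(M = \max_{B_{R}}u\) exceeds \(\max_{A+B_{1}}u\).  As \(A + B_{1}\) meets the interior of
  \(B_{R}\), the function \(u\) is not identically \(M\) there.  By the maximum principle, \(u < M\) in
  the interior of \(B_{R}\), and \(u(q) = M\) for some \(q \in \partial B_{R}\).  Take \(a\) and \(v\)
  as in Lemma~\ref{lem:scatter}\eqref{item:tangent}, and consider
  \[\gamma(\zeta) = (1 + \zeta/R)\,q + \bigl(1 - e^{\lambda(2\zeta^{2} - \zeta)}\bigr)v, \qquad
    \Delta = \{\zeta \in \C : |\zeta| \le 1/4,\ \re\zeta \ge -1/\lambda\}.\]
  The origin is an interior point of \(\Delta\), and \(\gamma(0) = q\).

  On the circular part of \(\partial\Delta\), we have \(t = \re\zeta \in [-1/20, 1/4]\) and
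  \[\re(2\zeta^{2} - \zeta) = 4t^{2} - t - 1/8 \le -1/16.\]
  There the exponential has modulus at most \(1/(4L)\), so \(|\gamma(\zeta) - (q+v)| \le 1/2\) and
  \(\gamma(\zeta) \in a + B_{1}\).

  On the straight part, \(\lambda\re(2\zeta^{2} - \zeta) \le 1 + 2/\lambda < 2\), so the coefficient
  of \(v\) has modulus less than~\(9\).  Since \(\ip{v}{q} = 0\),
  \[|\gamma(\zeta)|^{2} \le |R + \zeta|^{2} + 81L^{2}
    \le R^{2} - 2R/\lambda + 1/16 + 81L^{2} < R^{2}.\]

  Thus the subharmonic function \(u \circ \gamma\) is less than \(M\) everywhere on \(\partial\Delta\)
  and equals \(M\) at the origin, which is impossible.
\end{proof}

Let \(\C^{d}\) act on the Polish space \(C(\C^{d},\R)\), with the topology of locally uniform
convergence, by \((z \cdot x)(w) = x(w+z)\).  The functions with a period of length in \([1/n,n]\)
form a closed set, which misses the dense set of non-zero compactly supported functions.  The free
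part of the action is therefore a dense \(G_{\delta}\).

\begin{theorem}
  \label{thm:liouville}
  Let \(d \ge 2\), and let \(Y\) be an invariant comeager Borel set for the translation action on
  \(C(\C^{d},\R)\), for instance the free part.  Every Borel plurisubharmonic or Borel entire function
  on \(Y\) is constant on the orbit of a generic point.  In particular, the free part admits neither a
  separating Borel entire function nor a polynomially convex Borel toast.
\end{theorem}

\begin{proof}
  Let \(u\) be Borel plurisubharmonic on \(Y\).  The function
  \(u^{*}(x) = \vol(B_{1})^{-1}\int_{B_{2}}\max(u_{x},0)\) is finite and Borel, and
  \(u_{x} \le u^{*}(x)\) on \(B_{1}\) by the sub-mean value inequality.  For some \(M\), the set
  \(E = \{x \in Y : u^{*}(x) \le M\}\) is non-meager.  It is then comeager in an open set of the form
  \[U = \{x : |x - x_{0}| < \epsilon \text{ on } B_{r}\}.\]
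  Apply Theorem~\ref{thm:balls} with \(s = 2r+1\) to obtain sets \(A_{R}\) for all integers
  \(R \ge R_{0}\).  For \(n \ge R_{0}\), the set
  \[O_{n} = \{x : A_{R} \cdot x \subseteq U \text{ for some } R \ge n\}\]
  is open.  It is also dense.  Indeed, given a compact \(K \subseteq \C^{d}\), for large \(R\) the
  balls \(a + B_{r}\), \(a \in A_{R}\), are disjoint from \(K\) and from each other.  By Tietze's
  theorem, any continuous function on \(K\) has an extension that equals \(x_{0}(\cdot - a)\) on each
  \(a + B_{r}\).

  A generic \(x \in Y\) belongs to every \(O_{n}\) and satisfies \(a \cdot x \notin U \setminus E\)
  for all \(a\) in the countable set \(\bigcup_{R}A_{R}\).  For such an \(x\) there are arbitrarily
  large \(R\) with \(A_{R} \cdot x \subseteq E\).  For these \(R\) we have \(u_{x} \le M\) on
  \(A_{R} + B_{1}\), and hence on \(B_{R}\).  So \(u_{x}\) is bounded above on \(\C^{d}\), and is
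  constant by Liouville's theorem.

  For a Borel entire \(F\), apply this to \(u = |F|\).  A separating function for a free action is
  non-constant on every orbit, so the free part has none.  By~\cite[Thm.~4.3]{ds}, it has no
  polynomially convex Borel toast either.
\end{proof}

\section{Separating Borel Entire Functions}
\label{sec:separating}

Two applications of Lemma~\ref{lem:interpolation} will give \(d+1\) Borel entire functions that
separate points jointly.  To merge them into one, we use a classical theorem of \'E.~Borel.

\begin{theorem}[{cf.~\cite[Ch.~VII, \S1]{lang}}]
  \label{thm:borel}
  If \(h_{1}, \ldots, h_{m} \in \cE_{d}\) and \(h_{i} - h_{j}\) is non-constant for all \(i \ne j\),
  then \(e^{h_{1}}, \ldots, e^{h_{m}}\) are linearly independent over \(\C\).
\end{theorem}

The usual statement has \(d = 1\).  The general case follows by restricting to a complex line on
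which all the differences remain non-constant.

\begin{theorem}
  \label{thm:main}
  A Borel action of \(\C^{d}\) admits a separating Borel entire function if and only if it admits a
  non-degenerate Borel plurisubharmonic function.
\end{theorem}

\begin{proof}
  Suppose that \(F\) is separating, so that \(\Stab(x)\) is the group of periods of \(F_{x}\).  An
  entire function invariant under \(\R v\) is invariant under \(\C v\), so the identity component of
  this group is \(N(F_{x})\).  By Liouville's theorem, \(N(F_{x}) = N(|F_{x}|)\).  Hence \(|F|\) is
  non-degenerate.

  Conversely, let \(u\) be a non-degenerate Borel plurisubharmonic function.  Fix a Borel injection
  \(\alpha : X \to [0,1]\).

  \textbf{Case 1:} All stabilizers are discrete.  Then \(N(u_{x}) = \{0\}\) for all \(x\), and a
  cross-section exists.  Lemma~\ref{lem:interpolation} gives Borel entire functions
  \(F^{1}, \ldots, F^{d}\) such that the Borel set
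  \[\cC = \{x \in X : F^{j}_{x}(0) = 0 \text{ and } \nabla F^{j}_{x}(0) = e_{j}
    \text{ for } 1 \le j \le d\}\]
  meets every orbit, where \(e_{1}, \ldots, e_{d}\) is the standard basis.  Put
  \(u' = \sum_{j}|F^{j}|^{2}\).  By the inverse function theorem, each point of \(\cC_{x}\) is an
  isolated zero of \(u'_{x}\).  So \(\cC\) is a cross-section and \(N(u'_{x}) = \{0\}\).  Apply
  Lemma~\ref{lem:interpolation} again, now to \(u'\) and \(\cC\).  We get a cross-section
  \(\cD \subseteq \cC\) such that \(\cD_{x}\) is determined by \(F^{1}_{x}, \ldots, F^{d}_{x}\), and a
  Borel entire function \(G\) with \(G_{c}(0) = \alpha(c)\) and \(\nabla G_{c}(0) = 0\) for
  \(c \in \cD\).  Choose distinct irrational numbers \(\lambda_{1}, \ldots, \lambda_{d} > 1\), and let
  \[H = e^{G} + \sum_{j=1}^{d}\bigl(e^{F^{j}} + e^{\lambda_{j}F^{j}}\bigr).\]

  To see that \(H\) is separating, let \(\Sigma_{x}\) be the set of exponents \(G_{x}\), \(F^{j}_{x}\),
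  \(\lambda_{j}F^{j}_{x}\).  At a point of \(\cD_{x}\), their gradients are the \(2d+1\) distinct
  vectors \(0\), \(e_{j}\), \(\lambda_{j}e_{j}\).  Comparing gradients shows that, for distinct
  \(h, k \in \Sigma_{x}\),
  \begin{enumerate}
  \item\label{item:distinct} \(k - h\) is non-constant;
  \item\label{item:tag} if \(k - \lambda_{j}h\) is constant, then \(h = F^{j}_{x}\) and
    \(k = \lambda_{j}F^{j}_{x}\).
  \end{enumerate}
  Suppose that \(H_{x} = H_{y}\).  In the identity \(H_{x} - H_{y} = 0\), group the terms whose
  exponents differ by constants.  Each group sums to zero by Theorem~\ref{thm:borel}.
  By~\eqref{item:distinct}, it must consist of one term from each side.  So there is a bijection
  \(\Sigma_{x} \to \Sigma_{y}\) that changes each exponent by a constant in \(2\pi i\Z\).
  By~\eqref{item:tag} for \(y\), it sends \(F^{j}_{x}\) to \(F^{j}_{y}\) and \(\lambda_{j}F^{j}_{x}\)
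  to \(\lambda_{j}F^{j}_{y}\), and therefore \(G_{x}\) to \(G_{y}\).  Both \(F^{j}_{x} - F^{j}_{y}\) and
  \(\lambda_{j}(F^{j}_{x} - F^{j}_{y})\) lie in \(2\pi i\Z\), whence \(F^{j}_{x} = F^{j}_{y}\) for all
  \(j\).  Consequently \(\cD_{x} = \cD_{y}\).  For any \(a\) in this set,
  \[e^{\alpha(a \cdot x)} = e^{G_{x}(a)} = e^{G_{y}(a)} = e^{\alpha(a \cdot y)}.\]
  Thus \(a \cdot x = a \cdot y\), and \(x = y\).

  \textbf{Case 2:} The stabilizers are arbitrary.  The identity component \(V_{x} = N(u_{x})\) of
  \(\Stab(x)\) is a complex subspace that depends only on the orbit of \(x\).  Fix an ordering of the
  subsets of \(\{1, \ldots, d\}\).  Among the inclusion-maximal sets \(I\) for which the coordinate
  subspace \(\C^{I}\) meets \(V_{x}\) trivially, let \(I(x)\) be the first.  Then
  \(\C^{d} = \C^{I(x)} \oplus V_{x}\).  The sets \(X_{I} = \{x : I(x) = I\}\) are invariant, and they
  are Borel by Lemma~\ref{lem:smoothing}.

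  On the set \(X_{\varnothing}\) of fixed points, let \(H = \alpha\).  For \(I \ne \varnothing\), the
  action \(\C^{I} \acts X_{I}\) has discrete stabilizers.  The function \(u\) is non-degenerate for
  it, because \(u_{x}\) is \(V_{x}\)-invariant and so
  \(N(u_{x}|_{\C^{I}}) \subseteq \C^{I} \cap N(u_{x}) = \{0\}\).  Define \(H\) on \(X_{I}\) by applying
  Case~1 to this action.  For \(x \in X_{I}\) we have \(H_{x} = H_{x} \circ p\), where \(p\) is the
  projection onto \(\C^{I}\) along \(V_{x}\).  Hence \(H\) is Borel entire for the action of
  \(\C^{d}\), and \(x \mapsto H_{x}\) is injective on each \(X_{I}\).  In particular, \(\Stab(x)\) is
  the group of periods of \(H_{x}\).  So \(H_{x}\) determines \(I(x)\), and \(H\) is separating on all
  of \(X\).
\end{proof}

Plurisubharmonic functions can be glued by taking maxima, and this makes the criterion convenient to
verify.  The next proof combines the grid corridors of~\cite{gw} with subharmonic functions supported
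on strips, as used in~\cite{bgls}.

\begin{corollary}
  \label{cor:measure}
  For any free Borel action \(\C^{d} \acts X\) and any Borel probability measure \(\mu\) on \(X\),
  some invariant \(\mu\)-conull Borel set admits a separating Borel entire function.
\end{corollary}

\begin{proof}
  For each \(L\), there is a cross-section whose points are more than \(L\) apart within orbits and
  which comes within a fixed distance of every point of \(X\) (see~\cite[Thm.~4]{ssw2}).  Call the
  family of its open Voronoi cells a \emph{tiling}.  The cells are convex, have uniformly bounded
  diameter, and contain the balls of radius \(L/2\) about their centers.  For \(\rho < L/2\), let \(W\)
  be the set of \(x\) such that \(B_{\rho} \cdot x\) is not contained in a cell.  Shrinking a cell
  towards its center by the factor \(1 - 2\rho/L\) gives a set disjoint from \(W\), so \(W\) occupies
  at most a \(4d\rho/L\) fraction of each cell.  Averaging over \(w\) in a very large ball and using
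  Fubini's theorem, we find \(w\) with \(\mu\{x : w \cdot x \in W\} \le 5d\rho/L\).  Translating the
  cross-sections, we can therefore choose tilings \(\cT_{n}\), \(n \ge 1\), such that, with
  \(\ell_{n} = 4^{n}\),
  \begin{equation}
    \label{eq:cells}
    \mu\{x : B_{2d\ell_{n}} \cdot x \text{ is not contained in a cell of } \cT_{n}\} \le 2^{-n}.
  \end{equation}
  For \(x\) in the cell of \(\cT_{n}\) with center \(c\), define \(p_{n}(x) \in \C^{d}\) by
  \(x = p_{n}(x) \cdot c\).  Each \(p_{n}\) is bounded and Borel.

  Let \(\Gamma_{n} \subseteq \C^{d}\) be the set of points having at least one of their \(2d\) real
  coordinates in \(\ell_{n}\Z\).  Another averaging gives \(w_{n} \in \C^{d}\) such that
  \begin{equation}
    \label{eq:walls}
    \mu\{x : p_{n+1}(x) + w_{n} \in \Gamma_{n} + B_{n+2}\} \le 4d(n+2)/\ell_{n}.
  \end{equation}
  The function \(b(\zeta)\), equal to \(\re\cos\zeta\) for \(|\re\zeta| \le \pi/2\) and to \(0\)
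  elsewhere, is continuous, non-negative, and subharmonic.  Hence
  \[v_{n}(z) = \sum_{j=1}^{d}\sum_{k \in \Z}\bigl(b(z_{j} - k\ell_{n}) + b(iz_{j} - k\ell_{n})\bigr)\]
  is continuous and plurisubharmonic, is at least \(1\) on \(\Gamma_{n}\), and vanishes outside
  \(\Gamma_{n} + B_{2}\).

  We define bounded Borel functions \(u_{n}\) on the union of the cells of \(\cT_{n}\), continuous and
  strictly plurisubharmonic on each cell.  Here ``strictly'' means that, locally, the function stays
  plurisubharmonic after a small positive multiple of \(|z|^{2}\) is subtracted.  Start with
  \(u_{1} = |p_{1}|^{2}\).  If \(|u_{n}| \le M\), choose \(\epsilon > 0\) with
  \(\epsilon|p_{n+1}|^{2} \le 1\) and put
  \[V = (2M+2)\,v_{n}(p_{n+1} + w_{n}) + \epsilon|p_{n+1}|^{2} - M - 1.\]
  Let \(c\) be a center of \(\cT_{n+1}\).  The walls \((\Gamma_{n} - w_{n}) \cdot c\) cut its orbit
  into open cubes, and we call a cube \emph{good} if it lies in a cell of \(\cT_{n}\).  By convexity,
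  goodness can be tested on rational points, so it is a Borel condition.  On the cell of \(c\), let
  \(u_{n+1} = \max(u_{n},V)\) inside good cubes and \(u_{n+1} = V\) elsewhere.  Near the walls we have
  \(V > M\), so \(u_{n+1} = V\) there, and \(u_{n+1}\) has the required properties.  At points of a
  good cube farther than \(2\) from the walls we have \(V \le -M\), so \(u_{n+1} = u_{n}\) there.

  Let \(Y\) be the set of \(x\) such that, for every \(r\) and all sufficiently large \(n\), the ball
  \(B_{r} \cdot x\) lies in a cell of \(\cT_{n}\) and \(u_{n+1} = u_{n}\) on it.  This set is invariant
  and Borel.  It is conull by~\eqref{eq:cells}, \eqref{eq:walls}, and the Borel--Cantelli lemma.  On
  \(Y\), the function \(\lim_{n}u_{n}\) is strictly plurisubharmonic along orbits, hence
  non-degenerate, and Theorem~\ref{thm:main} applies.
\end{proof}

For \(d \ge 2\), we have not determined whether the toast hypothesis of~\cite{ds} is itself necessary
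for a free action to have a separating function.

\begin{question}
  If a free Borel action of \(\C^{d}\) has a non-degenerate Borel plurisubharmonic function, must it
  have a polynomially convex Borel toast?
\end{question}

\begin{remark}
  \label{rem:examples}
  Suppose that a free action has a polynomially convex toast, and let \(B_{r} \cdot c\) be contained
  in the region of \(c\) for all centers \(c\) of the lowest level.  Start the Oka--Weil induction
  of~\cite{gw}, in the form described in~\cite[Sec.~3]{ds}, from the coordinate functions.  With small
  enough errors, it gives a map \(F : X \to \C^{d}\) with Borel entire components such that
  \(|F_{c}(z) - z| < r/2\) on \(B_{r}\).  Then \(|F_{c}|\) is smaller at the origin than anywhere on
  \(\partial B_{r}\), so \(|F|\) is non-degenerate.  In this way Theorem~\ref{thm:main}
  recovers~\cite[Thm.~4.3]{ds}.

  More generally, the theorem applies to any action that has a Borel entire function \(F\) with
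  \(N(F_{x}) = \{0\}\) for all \(x\), however far \(x \mapsto F_{x}\) is from being injective.
  By~\cite{ssw}, this includes all free Borel actions of \(\C\).  The restriction \(d \ge 2\) in
  Theorem~\ref{thm:liouville} is therefore sharp.
\end{remark}

\end{document}
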